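\documentclass[12pt]{article}
\usepackage{a4,amsmath,amssymb,amsthm,mathrsfs}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\dist}{{\rm dist}}
\renewcommand{\Re}{{\rm Re}\,}
\renewcommand{\Im}{{\rm Im}\,}
\newcommand{\dbar}{{\overline\partial}}
\newcommand{\Cc}{\mathscr{C}}
\newcommand{\Fc}{\mathscr{F}}
\newcommand{\Pc}{\mathscr{P}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\R}{\mathbb{R}}
\renewcommand{\H}{\mathbb{H}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\one}{\mathbf{1}}

\title{Equidistribution of hyperbolic circles for foliations in the projective plane}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
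Consider a holomorphic foliation of $\P^2$ with hyperbolic singularities and no invariant algebraic curve, for instance a generic foliation of degree $d\geq2$. We prove that large hyperbolic circles and discs in the leaves equidistribute towards the harmonic measure, whatever their center. For these foliations, this removes both the logarithmic averaging and the exceptional set from the geometric ergodic theorem of Dinh, Nguy\^en and Sibony. We also show that the leafwise geodesic flow is mixing, and we count the intersections of any leaf with an algebraic curve avoiding the singularities.
\end{abstract}

\noindent
{\bf Classification AMS 2020:} 37F75, 37A25, 32M25.

\bigskip
\noindent
{\bf Notation.} We write $\D$ for the unit disc and $\H$ for the upper half-plane, with coordinate $z=x+iy$. The Poincar\'e metric has curvature $-1$, area form $\omega_P$ and distance $\dist_P$. The hyperbolic disc $\D_R$ is $r\D$, where $R=\log[(1+r)/(1-r)]$. On $\P^2$ we use the Fubini--Study distance $\dist$. The Euclidean Laplacian is $\Delta$, and $|K|$ is the Lebesgue measure of $K\subset\R$. The signs $\lesssim$ and $\simeq$ denote one-sided and two-sided bounds up to multiplicative constants.

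\section{Introduction}

Let $\Fc$ be a holomorphic foliation by curves on a compact complex manifold, with a finite singular set $E$. In general $\Fc$ has no transverse invariant measure, and the statistics of its leaves are described by the harmonic measures of L.~Garnett \cite{Garnett}. When the leaves are hyperbolic, these have the form $m_P=T\wedge\omega_P$, where $T$ is a directed positive harmonic current.

Let $\phi_a:\D\to L_a$ be a universal covering of the leaf through $a$, with $\phi_a(0)=a$. Dinh, Nguy\^en and Sibony \cite[Th.~7.1]{DNS1} proved a Birkhoff type theorem for the probability measures
$$m_{a,R}:=\frac1{M_R}(\phi_a)_*\Big(\log^+\frac r{|\zeta|}\,\omega_P\Big),$$
where $M_R$ normalizes the mass: if $T$ is extremal and $m_P$ has mass 1, then $m_{a,R}\to m_P$ for $m_P$-almost every $a$.

This theorem has since been strengthened in two directions. Chen \cite{Chen} showed that on a K\"ahler manifold the mass of $m_P$ is always finite, so that arbitrary isolated singularities are allowed. Forn\ae ss and Sibony \cite{FS2} proved that $T$ is unique for foliations of $\P^2$ with hyperbolic singularities and no invariant algebraic curve. The normalized Nevanlinna currents, which carry the same logarithmic weight, then converge for every $a$. This was extended to K\"ahler surfaces in \cite{DNS3}.

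The weight is essential in these works. Denote by $\sigma_{a,R}$ the image under $\phi_a$ of the uniform probability measure on the circle $\partial\D_R$. Then $m_{a,R}$ is asymptotic to the Ces\`aro mean $R^{-1}\int_0^R\sigma_{a,t}\,dt$, and this is why its limit values are harmonic. The same is not true of $\sigma_{a,R}$, or of the unweighted disc average
$$\beta_{a,R}:=\frac1{\omega_P(\D_R)}(\phi_a)_*\big(\one_{\D_R}\,\omega_P\big),$$
whose mass stays near the boundary circle. Bonatti and G\'omez-Mont \cite{BG} proved that discs equidistribute in non-elementary flat $\P^1$-bundles over a compact hyperbolic surface, where the Poincar\'e metric comes from the base. Matsumoto \cite{Matsumoto} added a class of homogeneous foliations. He also showed that discs may fail to equidistribute even when the harmonic measure is unique. We know of no earlier result on circles or unweighted discs for generic foliations of $\P^2$.

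In this paper we treat all foliations of $\P^2$ with hyperbolic singularities and no invariant algebraic curve. They are generic in each degree $d\geq2$ \cite{LS}. Our main result, Theorem \ref{th_main}, says that
$$\sigma_{a,R}\to m_P\quad\mbox{and}\quad\beta_{a,R}\to m_P\qquad\mbox{for every } a\in\P^2\setminus E,$$
locally uniformly in $a$. We deduce that an algebraic curve of degree $k$ avoiding $E$ has asymptotically $k/[(d-1)(1-r)]$ preimages in $r\D$ under each $\phi_a$. No hypothesis on exceptional minimal sets is needed. Our setting is narrower than that of \cite{DNS1}, and some restriction is unavoidable, since the conclusion fails on Inoue surfaces (Remark \ref{rk_inoue}). We do not obtain a rate of convergence.

The proof uses the geodesic and horocycle flows along the leaves. For non-singular foliations, their link with harmonic measures is due to Bakhtin and Mart\'inez \cite{BM}, and time averages along geodesics are studied in \cite{AY,BGM}. We follow a classical scheme from hyperbolic dynamics: Hopf's argument gives mixing, provided the strong stable and unstable foliations are not jointly integrable, see Plante \cite{Plante}. The transverse contraction that we use has the rate $(d+2)/(d-1)$ found by Deroin--Kleptsyn \cite{DK} and Nguy\^en \cite{N2}.

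The difficulty is that the phase space is not compact and the flows are not known to be even H\"older continuous, so smooth ergodic theory does not apply. We replace it by boundary function theory. In Section \ref{s_compare} we project a leaf onto a nearby one, as in \cite{DNS2}, but over a domain reaching the ideal boundary. We show that the projection has angular derivatives close to 1. In Section \ref{s_horo} we use the geometry of $\P^2$ to show that these derivatives are not constant on any set of positive measure. These two steps are the main new points.

\section{Foliations in the projective plane}\label{s_fol}

We fix, until the final remark, a foliation $\Fc$ of $\P^2$ without invariant algebraic curve, all of whose singular points are hyperbolic. This means that the two eigenvalues are non-zero with non-real ratio. The degree $d$ is then at least 2. Put
$$\gamma:=\frac1{d-1},\qquad \alpha:=\frac{d+2}{d-1}=1+3\gamma,\qquad \ell:=1+|\log\dist(\cdot,E)|.$$
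All leaves are hyperbolic \cite{CG,LN}. Let $Y$ be the space of universal covering maps $\phi$ from $\H$ onto leaves, with the topology of local uniform convergence, and let $\pi(\phi):=\phi(i)$. The formula $\eta(\phi(z)):=y\|\phi'(z)\|$ defines a function $\eta$ on $\P^2\setminus E$. A measure on $\P^2\setminus E$ is {\it harmonic} if it annihilates the leafwise Poincar\'e Laplacians of compactly supported test functions. We rely on three known results.

\begin{itemize}
\item[(F1)] The function $\eta$ is continuous, and $\eta\simeq\ell\cdot\dist(\cdot,E)$. See Candel--G\'omez-Mont \cite{CG} and \cite[Prop.~3.3]{DNS2}.
\item[(F2)] There is a unique harmonic probability measure $m_P=T\wedge\omega_P$, and it gives no mass to any leaf. See Forn\ae ss--Sibony \cite{FS1,FS2} and \cite{N3}; the correspondence between currents and measures is stated in \cite[Sect.~2]{N2}.
\item[(F3)] The function $\ell$ is $m_P$-integrable. This is the integrability theorem of Nguy\^en \cite{N1}.
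\end{itemize}

The foliation is induced by a homogeneous vector field $V$ of degree $d$ on $\C^3$. After adding a polynomial multiple of the radial field, we can assume that ${\rm div}\,V=0$. This normalization is classical and is used, for example, in \cite{AD}. As the singularities are non-degenerate,
$$\delta([Z]):=\frac{\|Z\wedge V(Z)\|}{\|Z\|^{d+1}}\simeq\dist([Z],E).$$

\begin{lemma}\label{l_lift}
Each $\phi\in Y$ has a holomorphic lift $\Phi:\H\to\C^3\setminus\{0\}$, unique up to a $(d-1)$-th root of unity, such that
$$\Phi'=V(\Phi)+b\,\Phi$$
for a holomorphic function $b=b_\phi$. The functions $\log\ell\circ\phi$ are uniformly Lipschitz for $\dist_P$. With constants independent of $\phi$,
\begin{equation}\label{e_lift}
y\|\Phi\|^{d-1}\simeq\ell\circ\phi,\qquad \|\Phi^{(k)}\|\lesssim y^{-k}\|\Phi\|,\qquad y|b|\lesssim\ell\circ\phi .
\end{equation}
\end{lemma}
\proof
Any holomorphic lift $\Phi_0$ satisfies $\Phi_0\wedge\Phi_0'=c\,\Phi_0\wedge V(\Phi_0)$, with $c$ holomorphic and nowhere zero. The required lifts are exactly the maps $c^\gamma\Phi_0$.

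By (F1), the hyperbolic gradient of $\log\dist(\phi,E)$ is $O(\ell\circ\phi)$, which gives the Lipschitz property. Next,
\begin{equation}\label{e_eta}
\eta\circ\phi=y\,\frac{\|\Phi\wedge\Phi'\|}{\|\Phi\|^2}=y\|\Phi\|^{d-1}\,\delta\circ\phi ,
\end{equation}
and the first estimate follows from (F1). So $\|\Phi\|$ varies by a bounded factor on hyperbolic discs of radius 1, and Cauchy's inequalities give the second estimate. The third follows from $b\Phi=\Phi'-V(\Phi)$.
\endproof

The construction shows that $\Phi$, up to a root of unity, and $b$ depend continuously on $\phi$. Since $\eta$ is bounded, the maps in $Y$ are uniformly Lipschitz from $(\H,\dist_P)$ to $\P^2$. By normality and the identity theorem, the topology of $Y$ is given by the distance
$$\dist_Y(\phi,\psi):=\sup_{w\in D_0}\dist(\phi(w),\psi(w)),\qquad D_0:=\{|w-i/2|\leq1/4\}.$$

The map $\pi:Y\to\P^2\setminus E$ is proper. Indeed, suppose that $\phi_n(i)$ converges in $\P^2\setminus E$. A limit value $\phi$ of $\phi_n$ avoids $E$ by Lemma \ref{l_lift}, so it maps $\H$ into a leaf. By continuity of $\eta$, its derivative at $i$ is extremal. Hence it is a covering map, by Schwarz's lemma.

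\section{Invariant measure on the space of covering maps}

For $z=x+iy\in\H$, let $p_z(w):=x+yw$. These maps form the affine group $P$, which acts on $Y$ by composition. The {\it geodesic flow} and the {\it horocycle flow} are
$$g_t\phi:=\phi\circ p_{ie^{-t}},\qquad h_x\phi:=\phi\circ p_{x+i}.$$
They satisfy $g_th_x=h_{e^tx}g_t$. The lift of $\phi\circ p_z$ is $y^\gamma\Phi\circ p_z$, so
\begin{equation}\label{e_scale}
b_{\phi\circ p_z}(i)=y\,b_\phi(z).
\end{equation}
For a bounded Borel function $u$ on $Y$, define
$$A_tu(\phi):=\int_0^1u(\phi\circ p_{x+ie^{-t}})\,dx.$$
Our aim is the convergence of $A_tu$. We start with its Ces\`aro means.

\begin{proposition}\label{p_cesaro}
There is a unique $P$-invariant probability measure $\nu$ on $Y$. It is ergodic for the geodesic flow, and $\pi_*\nu=m_P$. For every $\phi\in Y$ and every bounded continuous function $u$,
$$\lim_{R\to\infty}\frac1R\int_0^RA_tu(\phi)\,dt=\int u\,d\nu.$$
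\end{proposition}
\proof
We first show that these averages lose no mass at infinity. We use the potential $\chi:=\log(\eta/\delta)$, variants of which appear in \cite{Chen,N2}. Since $\chi=\log\ell+O(1)$, its sublevel sets are compact. By \eqref{e_eta},
$$y^2\Delta(\chi\circ\phi)=-1+2(d-1)\,\eta^2\circ\phi .$$
This is bounded, and $\chi\circ\phi$ has bounded oscillation on hyperbolic discs of radius 1. So its hyperbolic gradient is bounded.

Let $f$ be a smooth convex function with $f=0$ on $(-\infty,N]$, $f'=1$ on $[2N,\infty)$ and $f''\leq2/N$. Put $F:=f\circ\chi\circ\phi$. As $\eta$ tends to 0 at $E$, we have for large $N$
$$y^2\Delta F\leq-\tfrac12\one_{\{\chi\circ\phi\geq2N\}}+C/N,$$
with $C$ independent of $N$. The function $m(t):=\int_0^1F(x+ie^{-t})dx$ is non-negative, has bounded derivative, and satisfies
$$m''+m'=\int_0^1(y^2\Delta F)(x+ie^{-t})\,dx+O(e^{-t}).$$
The integral of the left-hand side over $[0,R]$ is bounded below independently of $R$. Hence
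$$\limsup_{R\to\infty}\frac1R\int_0^RA_t\one_{\{\chi\circ\pi\geq2N\}}(\phi)\,dt\leq\frac{2C}N .$$
So all limit values of the averages are probability measures. They are $P$-invariant, because $A_t(u\circ g_s)=A_{t+s}u$ and $A_t(u\circ h_x)=A_tu+O(e^{-t})$.

Now let $\nu$ be any $P$-invariant probability measure. For a test function $v$ on $\P^2\setminus E$, the function $z\mapsto\int v(\phi(z))d\nu(\phi)$ is constant. Taking its Laplacian shows that $\pi_*\nu$ is harmonic. So $\pi_*\nu=m_P$ by (F2).

If $v\in L^2(\nu)$ is invariant under the geodesic flow, then
$$\|v\circ h_x-v\|_{L^2}=\|v\circ h_{e^{-t}x}-v\|_{L^2}\to0\quad\mbox{as } t\to\infty.$$
So $v$ is $P$-invariant; this is Mautner's argument. Apply it to the function $u^+:=\limsup R^{-1}\int_0^Ru\circ g_t\,dt$, where $u\in\Cc_c(Y)$. By Fubini's theorem, $u^+(\phi)$ is equal, for $\nu$-almost every $\phi$, to the essential supremum of $x\mapsto u^+(h_x\phi)$ on $\R$. Geodesics of $\H$ with the same endpoint are asymptotic, and automorphisms of $\H$ preserve the null sets of $\partial\H$. So this supremum is a function $\widehat u$ of $\pi(\phi)$ alone, and it is defined without reference to $\nu$. Birkhoff's theorem gives $\int u\,d\nu=\int\widehat u\,dm_P$. Thus $\nu$ is unique, and the averages converge.

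Finally, the restriction of $\nu$ to a set invariant under the geodesic flow is $P$-invariant. So uniqueness implies ergodicity.
\endproof

Let $B$ be the primitive of $b_\phi$ vanishing at $i$. We call $\phi$ {\it regular} if, for Lebesgue almost every $x\in\R$,
\begin{equation}\label{e_reg}
\ell(\phi(x+iy))+|B(x+iy)|=o\big(\log(1/y)\big)\quad\mbox{as }y\to0.
\end{equation}
The set of regular points is $P$-invariant.

\begin{lemma}\label{l_reg}
The set of regular points has full $\nu$-measure.
\end{lemma}
\proof
By (F3) and \eqref{e_lift}, the function $\mathbf b(\phi):=b_\phi(i)$ is integrable and $z\mapsto\int b_\phi(z)d\nu(\phi)$ is holomorphic. By \eqref{e_scale}, the latter function is $y^{-1}\int\mathbf b\,d\nu$. So $\int\mathbf b\,d\nu=0$. Birkhoff's theorem then gives, for almost every $\phi$,
$$B(ie^{-R})=-i\int_0^R\mathbf b(g_t\phi)\,dt=o(R)\quad\mbox{and}\quad\int_R^{R+1}\ell(\phi(ie^{-t}))\,dt=o(R).$$
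Since $\log\ell\circ\phi$ is Lipschitz, \eqref{e_reg} holds at $x=0$. We conclude by invariance of $\nu$ under $h_x$ and Fubini's theorem.
\endproof

\section{Comparison of nearby leaves}\label{s_compare}

We will work on Privalov's sawtooth domains. For a compact set $K\subset[0,1]$ of positive measure, put
$$\Omega(K):=\{x+iy:\ \dist(x,K)<y<1\}.$$
This is the union of the cones $\{|x-x_0|<y<1\}$ with $x_0\in K$. At a density point of $K$, it contains the germ of every Stolz angle of $\H$.

The domain $\Omega(K)$ is a Jordan domain with rectifiable boundary, so the following classical facts hold, see \cite[Ch.~VI]{GM}. Harmonic measure and arc length have the same null sets. A bounded holomorphic function $G$ has non-tangential limits almost everywhere and is their integral against harmonic measure. Moreover, $\log|G|$ is at most the integral of its boundary values. In particular, if $G\not\equiv0$, its limits are non-zero almost everywhere.

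Let $\Pc$ denote the Poisson integral on $\H$. Let $\omega_z$ be the harmonic measure of $\Omega(K)$ at $z$. For a Borel set $F\subset K$ and $0<t<1$, we have
\begin{align}
\omega_z\big(F\cup\{0<y<t\}\big)&\leq2\,\Pc\one_{F\cup\{0<\dist(\cdot,K)<2t\}}(z),\label{e_hm1}\\
\omega_z\big(\partial\Omega(K)\setminus F\big)&\leq2\,\Pc\one_{\R\setminus F}(z).\label{e_hm2}
\end{align}
Both follow by comparing boundary values. If $y=\dist(x,K)>0$, the interval $(x-y,x+y)$ misses $K$ and has Poisson measure $1/2$ from $x+iy$. If $y=1$, the interval $[0,1]$ has Poisson measure less than $1/2$.

\medskip
Now fix a regular point $\phi$, a sequence $\phi_n\to\phi$ in $Y$, and $0<\epsilon<1/10$. Choose the lifts so that $\Phi_n\to\Phi$. By Egorov's theorem, \eqref{e_reg} holds uniformly on a compact set $K\subset[0,1]$ with $|K|>1-\epsilon/3$. Let $\Omega^+$ be the closure of $\Omega(K)$ in $\H$. It is simply connected and contains $i$. By Lemma \ref{l_lift}, for every $\kappa>0$,
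\begin{equation}\label{e_temp}
\ell\circ\phi+|B|\leq\kappa\log(1/y)+C_\kappa\quad\mbox{on }\Omega^+.
\end{equation}

For a smooth function $f$ on $\Omega^+$, we write $f=O^*(y^t)$ if
$$|\nabla^kf|\leq C_{k,\kappa}\,y^{t-k-\kappa}\quad\mbox{for all }k\geq0\mbox{ and }\kappa>0,$$
with constants independent of $n$. For vectors and forms, this refers to the coefficients. These estimates can be multiplied. We also have $1/f=O^*(y^{-t})$ if in addition $|f|\gtrsim y^{t+\kappa}$ for every $\kappa>0$. By \eqref{e_lift} and \eqref{e_temp},
$$\Phi=O^*(y^{-\gamma}),\qquad\|\Phi\|\gtrsim y^{-\gamma},\qquad\delta\circ\phi\gtrsim y^\kappa,\qquad J^{\pm1}=O^*(1),$$
where $J:=e^{(d+2)B}$. Let $N$ be the vector orthogonal to $\Phi$ and $V(\Phi)$ such that $\det(\Phi,V(\Phi),N)=J$. Since $\|\Phi\wedge V(\Phi)\|=\|\Phi\|^{d+1}\delta\circ\phi$, we get
$$N=O^*(y^{(d+1)\gamma})=O^*(y^{\alpha-\gamma}).$$
The next lemma describes the leaf of $\phi_n$ as a graph in the direction $N$.

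\begin{lemma}\label{l_graph}
For large $n$, there are smooth maps $s_n,\Lambda_n:\Omega^+\to\C$ and $\Psi_n:\Omega^+\to\H$ such that
\begin{equation}\label{e_graph}
\Phi_n\circ\Psi_n=e^{-\gamma\Lambda_n}W_n,\qquad W_n:=\Phi+s_nN.
\end{equation}
With $\epsilon_n:=|s_n(i)|$ and $v_n:=\Im\Psi_n$, they have the following properties.
\begin{enumerate}
\item[\rm(a)] $\epsilon_n\to0$. Moreover, $\Psi_n\to{\rm id}$ and $\Lambda_n\to0$ uniformly on compact subsets of $\Omega^+$.
\item[\rm(b)] $|s_n|\simeq\epsilon_n$ and $s_n=\epsilon_nO^*(1)$. In particular, $\dist(\phi,\phi_n\circ\Psi_n)\lesssim\epsilon_ny$.
\item[\rm(c)] $d\Psi_n=e^{\Lambda_n}\theta_n$, where $\theta_n=dz+\epsilon_nO^*(y^\alpha)$.
\item[\rm(d)] $v_n\simeq y|e^{\Lambda_n}|$.
\item[\rm(e)] $\dbar\Lambda_n=\epsilon_nO^*(y^{\alpha-1})$ and $|\Delta v_n|\lesssim\epsilon_nv_n/y$.
\end{enumerate}
\end{lemma}
\proof
Put $W:=\Phi+sN$, where $s$ is a small complex variable. The pull-back of $\Fc$ by $(z,s)\mapsto[W]$ is defined by the form $\det(W,V(W),dW)$. At $s=0$ this form is $J\,ds$. Write $V$ and $DV$ for their values at $\Phi$. The coefficient of $s$, apart from its $ds$ component, is
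$$\det(N,V,d\Phi)+\det(\Phi,DV\cdot N,d\Phi)+\det(\Phi,V,dN).$$
The first two terms are $-bJ\,dz$ and $-\det(\Phi,V,DV\cdot N)\,dz$. To compute the third, differentiate $\det(\Phi,V,N)=J$ and use Euler's identity $DV\cdot\Phi=d\cdot V$. We find $\big(bJ-\det(\Phi,DV\cdot V,N)\big)dz$. Since $\det(DV\cdot\Phi,V,N)=0$, the sum is $-J\,{\rm div}V\,dz=0$.

Each term in the expansion of the determinant has $d+2$ factors. A factor $\Phi$ contributes $y^{-\gamma}$, a factor $N$ contributes $y^{\alpha-\gamma}$, and a derivative in $z$ contributes $y^{-1}$. As $(d+2)\gamma=\alpha$, we obtain finite sums
$$J^{-1}\det(W,V(W),dW)=\Big(1+\sum_{j\geq1}s^jO^*(y^{j\alpha})\Big)ds+\sum_{j\geq2}s^jO^*(y^{(j-1)\alpha-1}),$$
where the last sum consists of forms in $dz$ and $d\overline z$. So, for $s$ in a fixed small disc, $[W]$ avoids $E$ and the pulled-back foliation is given by an integrable equation
$$ds=s^2\,\Xi(z,s).$$
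Here $\Xi$ is holomorphic in $s$ and is $O^*(y^{\alpha-1})$ uniformly in $s$. In particular, $\Xi$ is bounded, because $\alpha>1$.

Every point of $\Omega^+$ is reached from $i$ by a horizontal segment followed by a vertical one, of total length at most 3. Along such a path, $1/s$ varies by a bounded amount. So each small initial value $s(i)$ gives a solution on all of $\Omega^+$, with $|s|\simeq|s(i)|$. Differentiating the equation gives $s=|s(i)|\,O^*(1)$.

The line $s\mapsto[W]$ is transverse to $\phi$. By the implicit function theorem, the equation $\phi_n(w)=[\Phi(z)+sN(z)]$ has a unique solution $(w,s)$ near $(z,0)$, for $z$ in any given compact part of $\Omega^+$ and $n$ large. This solution tends to $(z,0)$. We take its value at $z=i$ as $(\Psi_n(i),s_n(i))$, and extend $s_n$ by the differential equation. Then $[W_n]$ maps $\Omega^+$ into the leaf of $\phi_n$, and we define $\Psi_n$ as its lift to $\H$. By uniqueness, $(\Psi_n,s_n)$ agrees with the implicit solution on compact sets. Now \eqref{e_graph} defines $\Lambda_n$, where we choose the branch with $\Lambda_n(i)\to0$. This proves (a) and (b).

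We drop the index $n$ from $W,\Psi,\Lambda,\theta,v$. Since $\det(W,V(W),dW)=0$, there is a 1-form $\theta$ such that
$$W\wedge dW=\theta\cdot W\wedge V(W).$$
Take the scalar product with $W\wedge V(W)$ and compare with the identity $\Phi\wedge d\Phi=dz\cdot\Phi\wedge V(\Phi)$. We get $\theta=dz+\epsilon_nO^*(y^\alpha)$. Substituting \eqref{e_graph} in $\Phi_n\wedge\Phi_n'=\Phi_n\wedge V(\Phi_n)$ gives $d\Psi=e^\Lambda\theta$. This is (c).

For large $n$, we have $\|W\|\simeq\|\Phi\|$ and $\dist([W],\phi)\leq\frac12\dist(\phi,E)$ on $\Omega^+$. Applying \eqref{e_lift} to $\phi_n$ and to $\phi$, we obtain $v|e^{-\Lambda}|\,\|W\|^{d-1}\simeq y\|\Phi\|^{d-1}$. This is (d).

Next we show that $d\Lambda=O^*(y^{-1})$. Put $U_k:=e^{(k+\gamma)\Lambda}\Phi_n^{(k)}\circ\Psi$. Then $U_0=W$, and $\|U_k\|\lesssim y^{-k}\|W\|$ by \eqref{e_lift} and (d). We also have
$$dU_k=(k+\gamma)U_k\,d\Lambda+U_{k+1}\theta,\qquad \gamma\,d\Lambda=\frac{\langle dW-U_1\theta,W\rangle}{\|W\|^2}.$$
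The second formula turns bounds for the derivatives of order at most $j$ of all $U_k$ into such bounds for $d\Lambda$. The first then gives the bounds of order $j+1$ for all $U_k$. By induction, $U_k=O^*(y^{-\gamma-k})$ and $d\Lambda=O^*(y^{-1})$.

Finally, write $\theta=(1+e_1)dz+e_2d\overline z$. Since $e^\Lambda\theta=d\Psi$ is closed,
$$(1+e_1)\Lambda_{\overline z}=e_2\Lambda_z+(e_2)_z-(e_1)_{\overline z},\qquad\Delta\Psi=4e^\Lambda\big(e_2\Lambda_z+(e_2)_z\big).$$
Together with (c), (d) and $\alpha>1$, this gives (e).
\endproof

So far, $\Lambda_n$ is only known to be small on compact sets. We now control it up to the real axis.

\begin{proposition}\label{p_boundary}
For large $n$, there is a compact set $K_n\subset K$ with $|K_n|>1-\epsilon$ such that
\begin{equation}\label{e_close}
|\Lambda_n|\leq\epsilon\quad\mbox{and}\quad|d\Psi_n-dz|\leq2\epsilon\quad\mbox{on }\Omega(K_n).
\end{equation}
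The boundary values of $\Psi_n$ define a map $\tau_n:K_n\to\R$, and $\tau_n-{\rm id}$ is $3\epsilon$-Lipschitz and bounded by $3\epsilon$. At almost every $x\in K_n$, the function $\Lambda_n$ has a real non-tangential limit $\Lambda_n(x)$, and
\begin{equation}\label{e_angular}
\Psi_n(z)=\tau_n(x)+e^{\Lambda_n(x)}(z-x)+o(|z-x|)
\end{equation}
as $z\to x$ non-tangentially.
\end{proposition}
\proof
{\it Step 1: a lower bound for $v_n$.} For $0<t<1$, put $q_t:=\min(\dist(\cdot,K),t)$. The Marcinkiewicz integral
$$I_t(x_0):=\int_\R\frac{q_t(x)}{|x-x_0|^2}\,dx$$
is finite for almost every $x_0\in K$ \cite[Ch.~I, \S2.3]{Stein}. At such points it decreases to 0 with $t$. Fix $t$ and a compact set $K^*\subset K$ with $|K^*|>1-2\epsilon/3$ on which $I_t\leq1/128$. Consider the barrier
$$w:=\tfrac14(y+y^2)-8\,\Pc q_t\leq y/2.$$

We claim that $w\leq v_n$ on $\Omega(K)$ for large $n$. On $\partial\Omega(K)\cap\{y\geq t\}$ this follows from (a). At a boundary point $x+iy$ with $0<y<t$, we have $q_t\geq y/2$ on $[x-y/2,x+y/2]$. This interval has Poisson measure greater than $1/4$, so $w\leq0$ at that point. At points of $K$, we have $\limsup w\leq0$. So if the claim fails, $w-v_n$ has a positive interior maximum. There $v_n<y/2$, and (e) gives
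$$\tfrac12=\Delta w\leq\Delta v_n\lesssim\epsilon_n.$$
This is impossible for large $n$.

On the cone over $x_0\in K^*$, the formula for the Poisson kernel gives $\Pc q_t\leq2yI_t(x_0)$. Hence $v_n\geq y/8$ on $\Omega(K^*)$. By (d), the functions $e^{-\Lambda_n}$ are uniformly bounded on $\Omega(K^*)$.

\smallskip
{\it Step 2: angular derivatives.} Let $S_n$ be the Cauchy transform of $\one_{\Omega(K)}\dbar\Lambda_n$. By (e), it is continuous on $\C$ and $\|S_n\|_\infty\to0$. The functions $G_n:=e^{S_n-\Lambda_n}$ are holomorphic and uniformly bounded on $\Omega(K^*)$. So $e^{\Lambda_n}$ has a finite non-zero non-tangential limit $\lambda_n(x)$ at almost every $x\in K^*$. If $x$ is also a density point, integrating (c) gives
$$\Psi_n(z)=\tau_n(x)+\lambda_n(x)(z-x)+o(|z-x|)$$
in every Stolz angle, for some $\tau_n(x)\in\C$. By (d), $\tau_n(x)$ is real. Since $\Psi_n$ takes its values in $\H$ and the angle is arbitrary, $\lambda_n(x)$ is real and positive.

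\smallskip
{\it Step 3: convergence in measure.} By Step 2, $\Im G_n\to0$ almost everywhere on $K^*$. By (a), $G_n\to1$ on the rest of $\partial\Omega(K^*)$. Fix $z_0\in\Omega(K^*)$, and let $\omega$ be the harmonic measure of this domain at $z_0$. Then $\Im G_n\to0$ in $L^2(\omega)$. We also have
$$\int\big[(\Re G_n-1)^2-(\Im G_n)^2\big]d\omega=\Re\big[(G_n(z_0)-1)^2\big]\to0.$$
So $G_n\to1$ in $L^2(\omega)$. In particular, the Lebesgue measure of
$$F_n:=\{x\in K^*:\ |G_n(x)-1|>\epsilon/10\}$$
tends to 0.

\smallskip
{\it Step 4: uniform control.} Let $t'>0$ be small and put
$$F_n':=F_n\cup\{0<\dist(\cdot,K^*)<2t'\}.$$
For large $n$, we have $|G_n-1|\leq\epsilon/10$ on $\partial\Omega(K^*)\cap\{y\geq t'\}$. By \eqref{e_hm1},
$$|G_n-1|\leq\epsilon/10+C\,\Pc\one_{F_n'}\quad\mbox{on }\Omega(K^*),$$
with $C$ independent of $n$ and $t'$. We can make $|F_n'|$ as small as we wish, by choosing $t'$ small and then $n$ large. The non-tangential maximal function of a Poisson integral is of weak type $(1,1)$. So there is a compact set $K_n\subset K^*$, with $|K_n|>1-\epsilon$, such that $|G_n-1|\leq\epsilon/5$ on $\Omega(K_n)$. This domain is connected and has $i$ in its closure. So \eqref{e_close} follows from (a) and (c) for large $n$, and Step 2 gives \eqref{e_angular} with $\Lambda_n(x)$ real.

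By \eqref{e_close} and (d), $\Psi_n$ extends continuously from $\Omega(K_n)$ to $K_n$, with real values. Two points $x,x'\in K_n$ are joined in the closure of $\Omega(K_n)$ by a path of length $\sqrt2|x-x'|$. Each $x\in K_n$ is also joined to $x+i$ by a vertical segment. Integrating \eqref{e_close} along these paths and using (a) gives the assertions on $\tau_n$.
\endproof

\begin{corollary}\label{c_equi}
For $u\in\Cc_c(Y)$, the family $(A_tu)_{t\geq0}$ is equicontinuous at every regular point.
\end{corollary}
\proof
Keep the above notation. Let $x\in K_n$, $0<y\leq1$ and $w\in D_0$. The point $x+yw$ lies in the cone over $x$. By \eqref{e_close}, the Poincar\'e distance between $\Psi_n(x+yw)$ and $\tau_n(x)+yw$ is $O(\epsilon)$. With Lemma \ref{l_graph}(b), we get for large $n$
$$\dist_Y\big(\phi\circ p_{x+iy},\ \phi_n\circ p_{\tau_n(x)+iy}\big)\leq C\epsilon,$$
where $C$ depends only on $\Fc$. By Proposition \ref{p_boundary}, the measures $\one_{K_n}dx$ and $(\tau_n)_*(\one_{K_n}dx)$ are both within $O(\epsilon)$ of $\one_{[0,1]}dx$ in total variation. If $\varpi$ is the modulus of continuity of $u$, it follows that
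$$\limsup_{n\to\infty}\ \sup_{t\geq0}|A_tu(\phi)-A_tu(\phi_n)|\leq\varpi(C\epsilon)+O(\epsilon)\|u\|_\infty.$$
The number $\epsilon$ and the sequence $\phi_n\to\phi$ are arbitrary.
\endproof

\section{Ergodicity of the horocycle flow}\label{s_horo}

By \eqref{e_angular}, the geodesic of $\phi$ ending at $x$ is asymptotic to the geodesic of $\phi_n$ ending at $\tau_n(x)$, with a time lag $\Lambda_n(x)$. We now show that this lag really varies with $x$. This replaces the non-integrability condition of the theory of Anosov flows.

\begin{proposition}\label{p_nonconstant}
In Proposition \ref{p_boundary}, fix a large $n$, and assume that $\phi$ and $\phi_n$ cover different leaves. Then $x\mapsto\Lambda_n(x)$ is not constant on any subset of $K_n$ of positive measure.
\end{proposition}
\proof
We drop the index $n$ from $s,W,\Psi,\Lambda$; constants may now depend on $n$. As the leaves are different, $s(i)\neq0$ and so $|s|\simeq1$. Suppose that $\Lambda(x)=\Lambda_0$ on a compact set $K'\subset K_n$ of positive measure. Fix exponents
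$$1+2\gamma<\beta<\beta'<\alpha,$$
with $\beta'$ not an integer. Let $m$ be the integer such that $m-1<\beta'<m$.

\medskip
\noindent
{\bf Claim.} If $x_0$ is a density point of $K'$, then $|\Lambda-\Lambda_0|+y|\nabla\Lambda|=O(y^\beta)$ in the cone over $x_0$.

\medskip
We first deduce the proposition from the claim. There is a compact set $K''\subset K'$ of positive measure over which the bound is uniform, so that it holds on $\Omega(K'')$. On this domain, put
$$\lambda:=e^{-\gamma(\Lambda-\Lambda_0)},\qquad X:=\lambda W-\Phi=(\lambda-1)\Phi+\lambda sN,\qquad\Sigma:=X\wedge\Phi'.$$
For every $\kappa>0$, we have
$$\|X\|+y\|\nabla X\|\lesssim y^{\beta-\gamma-\kappa}\quad\mbox{and}\quad\|\Phi'\|\lesssim y^{-1-\gamma-\kappa}.$$
Since $\beta>1+2\gamma$, the map $\Sigma$ tends to 0 as $y\to0$. On the other hand, identifying $\bigwedge^3\C^3$ with $\C$, we have $\Sigma\wedge\Phi=-\lambda sJ$. Hence
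\begin{equation}\label{e_lower}
\|\Sigma\|\gtrsim y^{\gamma+\kappa}.
\end{equation}

By \eqref{e_graph}, $\lambda W$ is a holomorphic function of $\Psi$. So $(\lambda W)_{\overline z}=\mu(\lambda W)_z$, where $\mu:=\Psi_{\overline z}/\Psi_z=O^*(y^\alpha)$. It follows that
$$\Sigma_{\overline z}=\mu\,(X_z+\Phi')\wedge\Phi'=\mu\,X_z\wedge\Phi'.$$
As $\alpha=1+3\gamma$, we get $\|\Sigma_{\overline z}\|\lesssim y^{\gamma+\beta-1-\kappa}$ for every $\kappa>0$. By \eqref{e_lower} and $\beta>1$, this gives $\|\Sigma_{\overline z}\|\lesssim\|\Sigma\|$. So $\Sigma_{\overline z}=Q\Sigma$ for a bounded matrix function $Q$.

We now use the similarity principle of Carleman, Bers and Vekua. Let $t>0$ be small. Replace $K''$ by a compact subset of positive measure and diameter less than $t$, and put $\Omega':=\Omega(K'')\cap\{y<t\}$. This is again a Jordan domain with rectifiable boundary. The Cauchy transform $\mathcal C$ has norm $O(t)$ on $L^\infty(\Omega')$. So the equation $M={\rm Id}+\mathcal C(\one_{\Omega'}QM)$ has a solution with $\|M-{\rm Id}\|\leq1/2$. It satisfies $M_{\overline z}=QM$ on $\Omega'$. Then $M^{-1}\Sigma$ is bounded and holomorphic on $\Omega'$, and tends to 0 at each point of $K''$. Therefore it vanishes identically. This contradicts \eqref{e_lower}.

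\smallskip
We turn to the claim, and translate so that $x_0=0$. By Lemma \ref{l_graph}(e), we have $|\Lambda_{\overline z}(w)|\lesssim|w|^{\beta'-1}$. With $dA$ the Euclidean area, define
$$S(z):=\frac{z^m}\pi\int_{\Omega(K')}\frac{\Lambda_{\overline z}(w)}{w^m(z-w)}\,dA(w).$$
Since $-2<\beta'-1-m<-1$, the integral of $|w|^{\beta'-1-m}/|z-w|$ over $\C$ converges. By homogeneity, it is a constant times $|z|^{\beta'-m}$. So $S$ is continuous and $|S(z)|\lesssim|z|^{\beta'}$. The function $H:=\Lambda-\Lambda_0-S$ is holomorphic and bounded on $\Omega(K')$, and $|H(x)|\lesssim|x|^{\beta'}$ almost everywhere on $K'$.

Let $z\to0$ in a Stolz angle, and put $F:=K'\cap[-y^{1-\kappa},y^{1-\kappa}]$. Since 0 is a density point,
$$\Pc\one_{\R\setminus F}(z)\leq\Pc\one_{\R\setminus K'}(z)+O(y^\kappa)\to0.$$
By \eqref{e_hm2}, the harmonic measure of $F$ in $\Omega(K')$ at $z$ tends to 1. The two-constants inequality gives $|H(z)|\lesssim y^{\beta'(1-\kappa)^2}$. Taking $\kappa$ small, we obtain $\Lambda-\Lambda_0=O(y^\beta)$ in every Stolz angle at 0. Finally, the Cauchy--Pompeiu formula on the disc $D$ of center $z$ and radius $y/2$ gives
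$$y|\nabla\Lambda(z)|\lesssim\sup_D\big(|\Lambda-\Lambda_0|+y|\Lambda_{\overline z}|+y^2|\nabla\Lambda_{\overline z}|\big)\lesssim y^\beta.$$
The claim follows.
\endproof

We can now run Hopf's argument. Let $Y_0$ be the set of regular points in the support of $\nu$. It is $P$-invariant and has full measure.

\begin{theorem}\label{th_horo}
The horocycle flow is ergodic with respect to $\nu$. For every $u\in\Cc_c(Y)$, we have $A_tu\to\int u\,d\nu$ in $L^2(\nu)$.
\end{theorem}
\proof
Let $\overline u$ be the orthogonal projection of $u$ onto the functions invariant under the horocycle flow. We have
$$A_tu=\Big(e^{-t}\int_0^{e^t}u\circ h_x\,dx\Big)\circ g_t.$$
By von Neumann's theorem, $\|A_tu-\overline u\circ g_t\|_{L^2}\to0$. So both assertions follow once we show that $\overline u$ is constant.

By Corollary \ref{c_equi} and the uniform continuity of $u$, the functions $(\phi,s)\mapsto A_{t+s}u(\phi)$, for large $t$, are equicontinuous at each point of the separable space $Y_0\times\R$. So along some sequence $t_k\to\infty$ they converge pointwise to a continuous function $f$ on $Y_0\times\R$. The function $f(\cdot,s)$ is the $L^2$ limit of $\overline u\circ g_{t_k+s}$. Therefore
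\begin{equation}\label{e_f}
f(h_x\phi,s)=f(\phi,s),\qquad f(g_t\phi,s)=f(\phi,s+t).
\end{equation}
These identities hold almost everywhere, hence everywhere on $Y_0$ by continuity.

For $\phi\in Y_0$, put
$$u_k^\phi(x,s):=u(\phi\circ p_{x+ie^{-t_k-s}}).$$
The mean of $u_k^\phi(\cdot,s)$ on an interval $[x,x+y]$ is $A_{t_k+s+\log y}u(\phi\circ p_{x+iy})$. By \eqref{e_f}, it tends to $f(\phi,s)$. So $u_k^\phi(\cdot,s)$ converges to the constant $f(\phi,s)$ in the weak$^*$ topology of $L^\infty(\R)$.

Fix $\phi\in Y_0$. By (F2), there is a sequence $\phi_n\to\phi$ in $Y_0$ of maps covering other leaves than that of $\phi$. Apply Section \ref{s_compare} with $\epsilon=1/20$, and fix a large $n$. By \eqref{e_angular} and Lemma \ref{l_graph}(b), for almost every $x\in K_n$,
$$u_k^\phi(x,s)-u_k^{\phi_n}\big(\tau_n(x),s-\Lambda_n(x)\big)\to0\quad\mbox{as }k\to\infty.$$
The map $\tau_n$ is bi-Lipschitz, and the functions $u_k^{\phi_n}$ are uniformly equicontinuous in $s$. Approximating $\Lambda_n$ uniformly by simple functions, we see that the second term converges weakly$^*$ on $K_n$ to $f(\phi_n,s-\Lambda_n(x))$. Hence, for almost every $x\in K_n$,
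$$f(\phi,s)=f(\phi_n,s-\Lambda_n(x))$$
for all rational $s$, and so for all $s$.

It follows that $\Lambda_n(x)-\Lambda_n(x')$ is a period of $f(\phi,\cdot)$ for almost all $x,x'\in K_n$. If this continuous function were not constant, its group of periods would be countable. Then $\Lambda_n$ would be constant on a set of positive measure, contrary to Proposition \ref{p_nonconstant}.

So $f$ does not depend on $s$. By \eqref{e_f} and the ergodicity of the geodesic flow, $f$ is a constant $c$. Finally, $\|\overline u-c\|_{L^2}=\|\overline u\circ g_{t_k}-c\|_{L^2}\to0$.
\endproof

\section{Equidistribution theorem for circles and discs}

We can now state and prove the main result. The measures $\sigma_{a,R}$ and $\beta_{a,R}$ are those of the introduction.

\begin{theorem}\label{th_main}
Let $\Fc$ be a holomorphic foliation of $\P^2$ with only hyperbolic singularities and no invariant algebraic curve. Let $E$ be its singular set and $m_P$ its harmonic probability measure. Then, for every bounded continuous function $u$ on $\P^2\setminus E$ and every $a\in\P^2\setminus E$,
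$$\lim_{r\to1}\frac1{2\pi}\int_0^{2\pi}u\big(\phi_a(re^{i\vartheta})\big)\,d\vartheta=\int u\,dm_P.$$
The convergence is uniform for $a$ in compact subsets of $\P^2\setminus E$. Thus $\sigma_{a,R}$, $\beta_{a,R}$ and $m_{a,R}$ all converge to $m_P$ as $R\to\infty$, locally uniformly in $a$.
\end{theorem}

We first prove the corresponding statement for horocycles.

\begin{proposition}\label{p_every}
For $u\in\Cc_c(Y)$, we have $A_tu\to\int u\,d\nu$ uniformly on compact subsets of $Y$. Moreover, the geodesic flow is mixing with respect to $\nu$.
\end{proposition}
\proof
We can assume that $u$ is real. Define
$$u^*(\phi):=\limsup_{t\to\infty,\ \psi\to\phi}A_tu(\psi),$$
where $\psi=\phi$ is allowed. This function is bounded and upper semi-continuous. Every neighbourhood of a point of $Y_0$ has positive measure. So Corollary \ref{c_equi} and Theorem \ref{th_horo} give $u^*=\int u\,d\nu$ on $Y_0$.

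From the identity
$$A_t(A_su)(\phi)=\int_0^1\!\!\int_0^1u\big(\phi\circ p_{x+e^{-t}x'+ie^{-t-s}}\big)\,dx\,dx',$$
we get $|A_{t+s}u-A_tA_su|\leq2e^{-t}\|u\|_\infty$. Let $s\to\infty$ and $\psi\to\phi$ in this inequality evaluated at $\psi$. By Fatou's lemma,
$$u^*(\phi)\leq A_tu^*(\phi)+2e^{-t}\|u\|_\infty\quad\mbox{for all }\phi\in Y\mbox{ and } t\geq0.$$
Now average over $t\in[0,R]$ and let $R\to\infty$. Proposition \ref{p_cesaro} and upper semi-continuity give
$$u^*(\phi)\leq\int u^*d\nu=\int u\,d\nu$$
for every $\phi\in Y$. The same inequality for $-u$ proves the first assertion.

For $v\in\Cc_c(Y)$ and $\epsilon>0$, the invariance of $\nu$ gives
$$\int(u\circ g_t)\,v\,d\nu=\int\frac1\epsilon\int_0^\epsilon u(g_th_x\phi)\,v(h_x\phi)\,dx\,d\nu(\phi).$$
Replacing $v(h_x\phi)$ by $v(\phi)$ produces an error which tends to 0 with $\epsilon$, uniformly in $t$. The inner mean then becomes $v(\phi)A_{t+\log\epsilon}u(\phi\circ p_{i\epsilon})$, which tends to $v(\phi)\int u\,d\nu$. This proves mixing.
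\endproof

\noindent{\it Proof of Theorem \ref{th_main}.}
All the measures involved are probability measures, so we can assume that $u$ has compact support in $\P^2\setminus E$. Choose $\phi\in Y$ with $\phi(i)=a$. When $a$ varies in a compact set, so does $\phi$.

Let $z_R(x)$ be the point at distance $R$ from $i$ on the geodesic ray from $i$ to $x\in\R$. Then
$$\langle\sigma_{a,R},u\rangle=\int_\R u\big(\phi(z_R(x))\big)\frac{dx}{\pi(1+x^2)}.$$
A direct computation gives, locally uniformly in $x$,
\begin{equation}\label{e_circle}
z_R(x)=x+i(1+x^2)e^{-R}+O(e^{-2R}).
\end{equation}
The functions $u\circ\phi$ are uniformly equicontinuous for $\dist_P$. So, with an arbitrarily small error for large $R$, we can restrict the integral to a bounded interval, cut it into short intervals $I_j$, and replace $1+x^2$ by a constant $c_j$ on $I_j$. It remains to consider the mean of $u(\phi(x+ic_je^{-R}))$ on $I_j$. This mean is $A_t(u\circ\pi)(\phi\circ p)$, where $p\in P$ maps $[0,1]$ onto $I_j$ and $t=R+\log(|I_j|/c_j)$. By Proposition \ref{p_every}, it tends to $\int u\,dm_P$, locally uniformly in $\phi$.

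Finally, $\beta_{a,R}$ and $m_{a,R}$ are averages of the measures $\sigma_{a,t}$. The weights do not depend on $a$, and their mass on any bounded range of $t$ tends to 0. So these measures converge as well.
\hfill$\square$

\bigskip
Margulis' thickening argument \cite{Margulis} now gives a counting theorem. It concerns the counting function itself, and not its logarithmic integral as in Nevanlinna theory.

\begin{corollary}
Let $\Fc$ be as in Theorem \ref{th_main}, of degree $d$. Let $C$ be an algebraic curve of degree $k$ disjoint from $E$. Denote by $n_a(r)$ the number of points of $\phi_a^{-1}(C)$ in $r\D$, counted with multiplicity. Then, for every $a\in\P^2\setminus E$,
$$\lim_{r\to1}\,(1-r)\,n_a(r)=\frac k{d-1}\cdot$$
\end{corollary}
\proof
Let $Q$ be a homogeneous equation of $C$. No leaf lies in $C$, so $Q\circ\Phi\not\equiv0$ for every $\phi\in Y$. Let $\rho_\epsilon(z,z')\geq0$ be a smooth kernel which depends only on $\dist_P(z,z')$, vanishes when this distance is at least $\epsilon$, and has integral 1 against $\omega_P$. Summing with multiplicity, set
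$$u_\epsilon(\phi(z)):=\sum_{Q(\Phi(z'))=0}\rho_\epsilon(z,z').$$
This defines a function on $\P^2\setminus E$. It is continuous by Hurwitz's theorem. It has compact support by Lemma \ref{l_lift}, since $C$ avoids $E$. Moreover,
\begin{equation}\label{e_sandwich}
\int_{\D_{R-\epsilon}}(u_\epsilon\circ\phi_a)\,\omega_P\leq n_a(r)\leq\int_{\D_{R+\epsilon}}(u_\epsilon\circ\phi_a)\,\omega_P.
\end{equation}

We compute the mean of $u_\epsilon$. On a fixed compact subset of $\H$, the $L^1$ norm of $\log(|Q(\Phi)|/\|\Phi\|^k)$ is continuous in $\phi$. It is also bounded when $\phi(i)$ is near $E$, so it is bounded on $Y$. On the same set, $|\log\|\Phi\||\lesssim\ell(\phi(i))$. By (F3), the function
$$G(z):=\int\log|Q(\Phi(z))|\,d\nu(\phi)$$
is therefore locally integrable. The lift of $\phi\circ p_z$ is $y^\gamma\Phi\circ p_z$ and $\nu$ is $P$-invariant. Hence $G=-k\gamma\log y+{\rm const}$. By the Poincar\'e--Lelong formula, the $\nu$-average of the zero divisors of $Q\circ\Phi$ is $k\gamma\,\omega_P/2\pi$. So $\int u_\epsilon\,dm_P=k\gamma/2\pi$.

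The area of $\D_{R\pm\epsilon}$ is asymptotic to $2\pi e^{\pm\epsilon}/(1-r)$. Apply Theorem \ref{th_main} to both sides of \eqref{e_sandwich}, and let $\epsilon\to0$.
\endproof

\begin{remark}\label{rk_inoue}\rm
Theorem \ref{th_main} does not hold in the generality of \cite[Th.~7.1]{DNS1}, even for almost every $a$. Here is a holomorphic version of Matsumoto's example \cite{Matsumoto}. An Inoue surface $S_M$ \cite{Inoue} is a compact quotient of $\H\times\C$. The group acts on the factor $\H$ by maps $z\mapsto\lambda^jz+c$, with $\lambda>1$ fixed, $j$ an integer and $c$ real. The sets $\H\times\{w\}$ cover the leaves of a non-singular holomorphic foliation, to which the theorem of \cite{DNS1} applies. Put $\tau:=2\pi/\log\lambda$. Then $u:=y^{i\tau}$ is a continuous function of modulus 1 on $S_M$. By \eqref{e_circle},
$$\langle\sigma_{a,R},u\rangle=c_\tau u(a)e^{-i\tau R}+o(1),\qquad\langle\beta_{a,R},u\rangle=\frac{c_\tau}{1-i\tau}u(a)e^{-i\tau R}+o(1),$$
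where
$$c_\tau=\frac1\pi\int_\R(1+x^2)^{i\tau-1}dx=\frac{\Gamma(\frac12-i\tau)}{\sqrt\pi\,\Gamma(1-i\tau)}\neq0.$$
So there is no point $a$ for which circles or discs equidistribute. In this example the time lag between nearby leaves is constant, which is exactly what Proposition \ref{p_nonconstant} excludes in $\P^2$.
\end{remark}

\end{document}
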